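\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\ta}{{}^{\tau}}
\newcommand{\vp}{\varphi}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\bSht}{\overline{\mathrm{Sht}}{}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
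\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Toroidal compactifications of stacks of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Drinfeld and L.~Lafforgue compactified the truncated stacks of Drinfeld shtukas, and Ngo Dac and Varshavsky obtained proper compactifications for $\mathrm{GL}_r$ with arbitrary modifications. We compactify all sufficiently regular truncations of the stack of $G$-shtukas without level structure, for every split reductive group $G$ and arbitrary modifications. Locally in the smooth topology, our compactification is the product of the usual local model with a toric variety. For minuscule modifications this gives smooth compactifications with relative normal crossings boundary. We deduce that the cohomology sheaves of each such truncation are lisse.
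\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve over $\Fq$ and let $G$ be a split connected reductive group over $\Fq$. A \emph{$G$-shtuka} with $n$ legs is a chain of $n$ modifications of $G$-bundles on $X$, together with an isomorphism from the Frobenius twist of the first bundle to the last one. Shtukas with bounded modifications form a Deligne--Mumford stack $\Sht$ over $X^n$ \cite{Var04,VLaf18}, the function field counterpart of a Shimura variety. In each degree it is exhausted by open substacks $\Sht^{\le p}$ of finite type, the Harder--Narasimhan truncations. These are in general not proper over $X^n$.

For $G=\mathrm{GL}_r$ with one simple zero and one simple pole, the truncations were compactified by Drinfeld \cite{Dri87} in rank two and by L.~Lafforgue \cite{Laf98} in all ranks. Without level structure, these compactifications are smooth over $X^2$ and their boundary has relative normal crossings. They are the geometric basis of the proof of the Langlands correspondence for $\mathrm{GL}_r$ \cite{Laf02}.

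Ngo Dac \cite{ND07} used geometric invariant theory to treat $\mathrm{GL}_r$ with arbitrary modifications, under a mild condition on $q$. Recently, Ngo Dac and Varshavsky \cite{NV26} constructed proper compactifications for $\mathrm{GL}_r$ and for division algebras by Langton's method. They leave general reductive groups to future work; an unpublished manuscript of theirs in this direction is mentioned in \cite{Yun24}. The main theorems of \cite{NV26} concern properness. For general modifications we know of no smooth or toroidal compactification in the literature, even for $\mathrm{GL}_2$.

In this paper we address both points: the group is any split reductive group, and we determine the singularities along the boundary. No condition on $q$ or on the characteristic is needed. Recall that $\Sht$ has a smooth morphism to a local model $\Loc$, the quotient of a Beilinson--Drinfeld Schubert variety by a jet group. The precise form of our result is Theorem \ref{Thm:Main}.

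\begin{thm*}
For every sufficiently regular $p$, the stack $\Sht^{\le p}$ is open and dense in an algebraic stack $\bSht^{\le p}$ with finite diagonal which is proper over $X^n$. There is a smooth morphism $\bSht^{\le p}\to\Loc\times\fT$, where $\fT$ is a toroidal stack over $\Fq$, and $\Sht^{\le p}$ is the preimage of the open stratum of $\fT$.
\end{thm*}

Resolving $\fT$ gives compactifications with the same properties as those of Drinfeld and Lafforgue.

\begin{thm*}[Corollary \ref{Cor:NC}]
If the modifications are minuscule and $p$ is sufficiently regular, then $\Sht^{\le p}$ is the complement of a relative normal crossings divisor in a stack which is smooth and proper over $X^n$.
\end{thm*}

Let us describe the proof and the origin of its ingredients. As in \cite{Dri87,Laf98,NV26}, the Frobenius isomorphism is allowed to degenerate in the wonderful compactification. Our stability condition is a Frobenius-twisted form of the one for gauged maps \cite{GSW16,HH23}, and is close in spirit to \cite{ND07}. For semistable reduction we minimise a height on the set of all integral models, in the manner of non-archimedean Kempf--Ness theory \cite{Bur92}. Two models are compared through the determinant of cohomology, as in \cite{Hei17}, and an unstable model is improved by a modification of the kind used by Langton \cite{Lan75}. The minimum exists by the maximum modulus principle, so we never have to show that an algorithm terminates.

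To control the singularities we use stable maps, as Campbell \cite{Cam19} did for Drinfeld's compactification of $\Bun_B$. The stack $\fT$ records the rational tails of these maps. Its cones are those familiar from stable logarithmic maps \cite{AC14,GS13}, though we do not need that theory. Since Frobenius has zero differential, smoothness over $\Loc\times\fT$ reduces to the vanishing of one cohomology group on $X$, and we show that stability forces this vanishing.

The theorem also has a cohomological consequence. Xue \cite{Xue20} proved that the cohomology sheaves of stacks of shtukas, which are inductive limits over all truncations, are ind-lisse. Without level structure we obtain this before passing to the limit.

\begin{thm*}[Corollary \ref{Cor:Lisse}]
For sufficiently regular $p$, the compactly supported intersection cohomology sheaves of $\Sht^{\le p}$ are lisse on all of $X^n$.
\end{thm*}

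With a level structure, normalisation still yields a proper compactification (Remark \ref{Rem:Level}), but we make no claim about its singularities. Non-split groups are not treated.

Section \ref{Sec:Deg} introduces degenerate shtukas and their stability, and Section \ref{Sec:Main} contains the construction and the main theorem. In Section \ref{Sec:Local} we study the local structure and reduce the theorem to two propositions, which are proved in Sections \ref{Sec:Red} and \ref{Sec:Est}.

\section{Degenerate shtukas and their filtrations}\label{Sec:Deg}

We write $g_X$ for the genus of $X$, $k$ for an algebraically closed field containing $\Fq$, and $F=k(X)$. For a scheme $S$, the endomorphism $\mathrm{id}\times\mathrm{Frob}_S$ of $X_S=X\times S$ is denoted by $\tau$. It induces an automorphism of $F$ and preserves degrees of bundles on $X_k$.

Fix a split maximal torus and a Borel subgroup $T\subset B\subset G$, with roots $\Phi\supset\Phi^+$, simple roots $\alpha_1,\dots,\alpha_r$ and Weyl group $W$. Let $G'$ be the derived group, and put $G^{\ab}=G/G'$, $T'=T\cap G'$, $\g=\mathrm{Lie}\,G'$ and $\Lambda=X_*(T')$. The scalar product
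$$(\lambda,\lambda')=\sum_{\alpha\in\Phi}\alpha(\lambda)\alpha(\lambda')$$
identifies $\Lambda_\Q$ with $\Q\Phi$, so that $\alpha(\lambda)=(\alpha,\lambda)$ and $\Lambda\subseteq\Z\Phi$. The dominance order is denoted by $\le$. We fix $\omega_i\in\Lambda$ with $(\omega_i,\alpha_i)>0$ and $(\omega_i,\alpha_j)=0$ for $j\ne i$. Let $V_i$ be the simple $G^{\ad}$-module of highest weight $\omega_i$.

For $J\subseteq\{1,\dots,r\}$, let $P_J=M_JU_J$ and $P_J^-=M_JU_J^-$ be the standard parabolic subgroup and its opposite, where $M_J$ has simple roots $\alpha_j$, $j\in J$, and root system $\Phi_J$. For $\lambda\in\Lambda_\Q$, let $P_\lambda\supset T$ be the parabolic subgroup whose roots satisfy $(\alpha,\lambda)\ge0$. The same letters denote the images in $G^{\ad}$, and Lie algebras are taken inside $\g$.

\subsection{Shtukas}\label{Subsec:Sht}

Fix dominant coweights $\mu_1,\dots,\mu_n$ of $G$ and a degree $\gamma\in\pi_1(G)$. The Hecke stack $\Hk$ classifies points $x_1,\dots,x_n$ of $X$ and chains $\cE_0\dashrightarrow\cdots\dashrightarrow\cE_n$ of $G$-bundles, where $\cE_0$ has degree $\gamma$ and the $j$-th arrow is a modification at $x_j$ bounded by $\mu_j$. The stack $\Sht$ classifies in addition an isomorphism $\vp:\ta\cE_0\to\cE_n$.

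We use the following facts from \cite{Var04,VLaf18}. The morphism $\Hk\to X^n\times\Bun_G$ given by the legs and $\cE_0$ is projective. Let $\Gr\to X^n$ be the reduced Schubert variety of bounded chains with $\cE_n$ trivialised; it is smooth over $X^n$ if all $\mu_j$ are minuscule. For $D=N\sum x_j$ with $N$ large, the Weil restriction $G_D$ acts on $\Gr$, and we put $\Loc=[G_D\backslash\Gr]$. A point of $\Hk$ amounts to a point of $\Loc$, a bundle $\cE_n$ of the appropriate degree, and an isomorphism of $\cE_n|_D$ with the torsor underlying the point of $\Loc$.

Let $\cH$ be the stack of points of $\Hk$ with an isomorphism $\theta:\ta\cE_0^{\ab}\to\cE_n^{\ab}$. It is affine and of finite type over $\Hk$. Hence it is of finite type over $\Bun_G$ and has affine diagonal.

\subsection{The wonderful compactification}

Let $\overline G$ be the wonderful compactification of $G^{\ad}$. The following hold in every characteristic \cite[Chapter 6]{BK05}, \cite{Rit01}.

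\begin{enumerate}
\item[(W1)] Every point of $\overline G(F)$ has the form $g\,e_Jh^{-1}$, with $g,h\in G^{\ad}(F)$ and a unique subset $J$. The base point $e_J$ commutes with $M_J$ and satisfies $U_Je_JU_J^-=e_J$. For $J=\{1,\dots,r\}$ it is the identity.
\item[(W2)] The map $G^{\ad}\to\mathbb P(\mathrm{End}\,V_i)$ extends to $\overline G$. It sends $e_J$ to the projector onto the sum $V_i^J$ of the weight spaces with weights in $\omega_i-\sum_{j\in J}\mathbb N\alpha_j$. If $\cO_i(1)$ is the pull-back of $\cO(1)$, then $\bigotimes_i\cO_i(1)$ is ample.
\item[(W3)] Let $\cA=[\mathbb A^r/T']$, where $T'$ acts through the simple roots. There is a smooth representable $G'\times G'$-invariant morphism $\overline G\to\cA$ whose fibre over $\mathbf 1=(1,\dots,1)$ is $G'$. The action map from $\g\oplus\g$ to its relative tangent bundle $\Theta$ is surjective, with kernel $\mathfrak p_J\times_{\mathfrak m_J}\mathfrak p_J^-$ at $e_J$.
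\end{enumerate}

The morphism in (W3) is the quotient by $T'$ of the abelianisation map on the non-degenerate locus of the Vinberg monoid of $G'$. The description of $\Theta$ is read off from the big cell $U_\emptyset^-\times T'\times\mathbb A^r\times U_\emptyset$ of this locus. Letting the diagonal centre of $G$ act trivially, we extend the action of $G'\times G'$ to $G\times_{G^{\ab}}G$.

On $X\times\cH$ the triple $(\cE_n,\ta\cE_0,\theta)$ is a torsor under this group. Twisting $\overline G$ by it gives a projective morphism $\cI\to X\times\cH$ and a smooth morphism
\begin{equation}\label{Eq:Ab}
\cI\longrightarrow X\times\cH\times\cA.
\end{equation}
The sections of the fibre over $\mathbf 1$ are the isomorphisms $\ta\cE_0\to\cE_n$ which induce $\theta$. We keep the notation $\cO_i(1)$ and $\Theta$ on $\cI$.

A weight $a$ of $V_i$ satisfies $|a|\le|\omega_i|$. Therefore, if $a\ne\omega_i$, then $\alpha_i$ occurs in $\omega_i-a$. In particular $V_i^J$ is a line for $i\notin J$.

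\subsection{Filtrations of bundles}

Let $\cE$ be a $G$-bundle on $X_k$. It is trivial over $F$ by Steinberg's theorem. A \emph{frame} of $\cE$ is a trivialisation of $\cE^{\ad}$ over $F$. It determines a reduction of $\cE$, over all of $X_k$, to every parabolic subgroup containing $T$. For a Borel subgroup $B'\supset T$, define $d_{B'}\in\Lambda_\Q$ by requiring that the line bundle attached to the $B'$-reduction and to a character $a\in\Z\Phi$ has degree $(a,d_{B'})$.

A \emph{filtration} $f=f_\lambda$ of $\cE$ consists of a frame and an element $\lambda\in\Lambda_\Q$. Changing the frame by an element of $W$, we may always assume that $\lambda$ is dominant. We put
$$\deg f=(\lambda,d_{B'})\qquad\text{for any }B'\text{ with }T\subset B'\subseteq P_\lambda,$$
and let $\gr_f\cE$ be the $G$-bundle induced from the Levi quotient of the $P_\lambda$-reduction. If $\lambda\in\Lambda$, let $\g(\cE)^{\ge l}$ be the subbundle where $\lambda$ has weights at least $l$. Since $\g(\cE)$ has degree zero,
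\begin{equation}\label{Eq:Deg}
\deg f=\sum_{\alpha\in\Phi}(\alpha,\lambda)(\alpha,d_{B'})=\sum_{l\in\Z}\deg\g(\cE)^{\ge l}\in\Z.
\end{equation}

\begin{lemma}[cf.\ \cite{Beh95}]\label{Lem:Concave}
In a fixed frame, $\deg f_{\lambda+\lambda'}\ge\deg f_\lambda+\deg f_{\lambda'}$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Lambda$ and let $V$ be the simple module with extremal weight $\lambda$. Its $\lambda$-weight space spans a line subbundle of $V(\cE)$ of degree $\deg f_\lambda$. For any $B'\supset T$, this subbundle has a non-zero map to the graded piece of weight $\lambda$ of the $B'$-filtration of $V(\cE)$. So $\deg f_\lambda=\min_{B'}(\lambda,d_{B'})$ is a minimum of linear functions.
\end{proof}

Let $\nu=\nu(\cE)\in\Lambda_\Q$ be the dominant Harder--Narasimhan type of $\cE^{\ad}$. We need the following standard facts \cite{Beh95,Sch15}.

\begin{enumerate}
\item[(H1)] For dominant $\lambda$ one has $\deg f_\lambda\le(\lambda,\nu)$. In a frame adapted to the canonical reduction, equality holds whenever $P_\lambda\supseteq P_\nu$, and $\gr_{f_\nu}\cE$ has type $\nu$.
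\item[(H2)] The types $\nu$ lie in a lattice. Each of the conditions $\nu\le p$ and $|\nu|\le c$ defines an open substack of finite type in the stack of bundles of degree $\gamma$.
\item[(H3)] The adapted frame can be chosen with $|d_B-\nu|$ bounded in terms of $X$ and $G$.
\item[(H4)] For fixed $\lambda$ and a family of bundles over a scheme of finite type, the $P_\lambda$-reductions with $\deg f_\lambda$ bounded below form a scheme of finite type.
\end{enumerate}

Here (H3) holds because every bundle has a Borel reduction, and the semistable bundles under the adjoint group of a Levi subgroup form a bounded family. For (H4), the reductions are sections of $\cE/P_\lambda$ of bounded degree with respect to a relatively ample line bundle.

For $p\in\Lambda_\Q$, the truncation $\Sht^{\le p}$ is the open substack where $\nu(\cE_0)\le p$.

\subsection{Stability}

\begin{definition}
A \emph{degenerate shtuka} over $k$ is a point of $\cH(k)$ with a section $\vp$ of $\cI$ over $X_k$ such that $\deg\vp^*\cO_i(1)\le0$ for all $i$.
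\end{definition}

Every shtuka gives a degenerate shtuka. The line bundle $\vp^*\cO_i(-1)$ is a subbundle of $\mathcal Hom(V_i(\ta\cE_0),V_i(\cE_n))$, and the modifications have bounded poles. So we obtain non-zero maps
\begin{equation}\label{Eq:Phi}
\vp_i:V_i(\ta\cE_0)\otimes L_i\longrightarrow V_i(\cE_0),\qquad\deg L_i\ge-c_0,
\end{equation}
where $L_i$ is a line bundle and $c_0\ge0$ depends only on $G$ and the $\mu_j$.

A frame of $\cE_0$ induces frames of $\ta\cE_0$ and $\cE_n$, and thus turns $\vp$ into a point of $\overline G(F)$. A change of frame by $g$ replaces $\vp$ by $g^{-1}\vp\,\tau(g)$. Let $\vp_i^{ab}$ be the block of $\vp_i$ from the weight space $b$ to the weight space $a$.

Fix a regular dominant $p\in\Lambda_\Q$ and write $\delta=p/(q-1)=\sum_i\delta_i\omega_i$. For a filtration $f=f_\lambda$ of $\cE_0$ we set
$$m_i(f)=\max\{(\lambda,qb-a)\mid\vp_i^{ab}\ne0\},\qquad m(f)=\sum_i\delta_im_i(f).$$
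The number $m_i(f)$ is a Hilbert--Mumford weight for the cocharacter $(\lambda,q\lambda)$ of $G\times G$. It is therefore unchanged when $\vp$ is multiplied on either side by an element of $P_\lambda(F)$. In particular it depends only on $\lambda$ and the $P_\lambda$-reduction.

\begin{definition}
A degenerate shtuka is \emph{semistable} if $\deg f\le m(f)$ for every filtration $f$ of $\cE_0$. It is \emph{stable} if the inequality is strict whenever $\lambda\ne0$.
\end{definition}

\begin{lemma}\label{Lem:Weight}
For each frame there are $w,w'\in W$ such that, for all dominant $\lambda$,
$$m(f_\lambda)=(\delta,\eta),$$
where $\eta$ is the $M_J$-dominant element of $W_J(qw^{-1}\lambda-w'^{-1}\lambda)$. In particular $|m(f_\lambda)|\le\kappa|\lambda|$ with $\kappa=(q+1)|\delta|$.
\end{lemma}

\begin{proof}
By (W1) and the Bruhat decompositions of $G$ and $M_J$, we have $\vp\in B(F)\,\dot w'e_J\dot w^{-1}B(F)$ for some $w,w'$. We may drop the two factors in $B(F)$. The non-zero blocks are then indexed by $(a,b)=(w'a_0,wa_0)$, where $a_0$ is a weight of $V_i^J$. These weights form a $W_J$-stable set with highest element $\omega_i$, so $m_i(f_\lambda)=(\omega_i,\eta)$.
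\end{proof}

Subdivide the dominant chamber by the hyperplanes $(\alpha,qw\lambda-w'\lambda)=0$, for $\alpha\in\Phi$ and $w,w'\in W$. Let $\mathcal R\subset\Lambda$ be a finite set of generators of the rays of this fan. By the lemma, $m(f_\lambda)-\deg f_\lambda$ is linear on each cone. Hence semistability and stability can be tested with $\lambda\in\mathcal R$.

We call $p$ \emph{generic} if $(\delta,qw\lambda-w'\lambda)\notin\Z$ for all $\lambda\in\mathcal R$ and $w,w'\in W$. Since $q>1$, the vectors $qw\lambda-w'\lambda$ are non-zero, so this excludes a locally finite set of hyperplanes.

\begin{corollary}\label{Cor:Generic}
A semistable degenerate shtuka satisfies $|\nu(\cE_0)|\le\kappa$. If $p$ is generic, it is stable.
\end{corollary}

\begin{proof}
The canonical reduction gives $|\nu|^2=\deg f_\nu\le\kappa|\nu|$. If $p$ is generic and $\lambda\in\mathcal R$, then $\deg f_\lambda$ is an integer and $m(f_\lambda)$ is not.
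\end{proof}

\section{Stable shtukas: main result}\label{Sec:Main}

\subsection{The construction}

By a \emph{curve with tails} we mean a connected nodal curve $C$ of arithmetic genus $g_X$ with a morphism $\pi:C\to X$ of degree one. Over $k$, it consists of a main component, mapped isomorphically to $X_k$, and of trees of rational curves contracted by $\pi$.

Let $\cK\to\cH$ be the stack of unpointed stable maps $u:C\to\cI$ such that $C\to X$ is a curve with tails and each $u^*\cO_i(1)$ has total degree zero. Over any base, stable maps of fixed genus and degree to a projective scheme form a proper algebraic stack with finite diagonal \cite[Section 2]{AO01}. By (W2), the morphism $\cK\to\cH$ is therefore proper with finite diagonal.

The bundle $u^*\cO_i(1)$ has non-negative degree on each contracted component. So the restriction of $u$ to the main component is a degenerate shtuka. Let $\cK^{ss}$ be the locus where it is semistable; this locus is open by Lemma \ref{Lem:Open} below.

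Let $\fM$ be the algebraic stack of curves with tails together with a morphism to $\cA$. Such a morphism is a $T'$-torsor $\mathcal P$ on $C$ with a section of each line bundle $\alpha_i(\mathcal P)$. By \eqref{Eq:Ab} there is a morphism $\cK\to\fM$. Let $o:\Spec\Fq\to\fM$ be the point given by $C=X$ and the constant map $\mathbf 1$. Then
\begin{equation}\label{Eq:Fibre}
\cK\times_{\fM,o}\Spec\Fq=\Sht.
\end{equation}

\begin{definition}
Let $\fT$ be the relative normalisation of $\fM$ in the morphism $o$. The stack of \emph{stable shtukas} is $\bSht^{\le p}=\cK^{ss}\times_\fM\fT$.
\end{definition}

\subsection{Main results}

We say that $p$ is \emph{sufficiently regular} if all $(\alpha_i,p)$ exceed a constant which depends only on $X$, $G$ and the $\mu_j$. The constant is specified in Section \ref{Sec:Est}. By (H2), adding to $p$ a small positive combination of simple roots does not change $\Sht^{\le p}$. Assuming that $p$ is generic is thus no restriction.

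\begin{theorem}\label{Thm:Main}
Let $p$ be sufficiently regular and generic.
\begin{enumerate}
\item The morphism $o:\Spec\Fq\to\fT$ is a dense open immersion. The stack $\fT$ has a smooth cover by schemes which are smooth over normal affine toric varieties, such that the preimages of $o$ and of the open torus agree.
\item The morphism $\bSht^{\le p}\to\Loc\times\fT$ is smooth. The preimage of $\Loc\times o$ is $\Sht^{\le p}$, which is therefore open and dense.
\item The stack $\bSht^{\le p}$ has finite diagonal and is proper over $X^n$.
\end{enumerate}
\end{theorem}

We keep the assumptions on $p$ in the following consequences.

\begin{corollary}\label{Cor:NC}
If all $\mu_j$ are minuscule, then $\Sht^{\le p}$ is the complement of a relative normal crossings divisor in a stack with finite diagonal which is smooth and proper over $X^n$.
\end{corollary}

Let $\ell$ be a prime not dividing $q$, let $\mathrm{IC}$ be the $\overline\Q_\ell$-intersection complex of $\Sht^{\le p}$, and let $\rho:\Sht^{\le p}\to X^n$ be the morphism given by the legs.

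\begin{corollary}\label{Cor:Lisse}
For arbitrary $\mu_j$, the sheaves $R^i\rho_!\mathrm{IC}$ are lisse on $X^n$.
\end{corollary}

\begin{remark}\label{Rem:Level}
Let $\Sigma\subset X$ be a finite subscheme. Shtukas with level $\Sigma$ form a finite \'etale cover of $\Sht^{\le p}$ over $(X\setminus\Sigma)^n$. The normalisation of $\bSht^{\le p}|_{(X\setminus\Sigma)^n}$ in this cover is finite over it, and so compactifies the cover over $(X\setminus\Sigma)^n$.
\end{remark}

\section{Local structure of the compactification}\label{Sec:Local}

In this section we describe $\fT$ and deduce Theorem \ref{Thm:Main} from two statements about degenerate shtukas.

\subsection{The toroidal stack}

\begin{proposition}\label{Prop:Toric}
The morphism $\fT\to\fM$ is finite, and Theorem \ref{Thm:Main}(1) holds.
\end{proposition}

\begin{proof}
Relative normalisation commutes with smooth base change. We may therefore work near a geometric point $(C_0,\mathcal P_0)$ of the stack of curves with tails and a $T'$-torsor.

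Adding marked points makes $C_0$ a point of a Fulton--MacPherson space $X[N]$ \cite{FM94}. This space is smooth, and it is smooth over the stack of curves with tails. Its boundary has simple normal crossings, and the boundary components through a point correspond to the nodes of the curve. Let $E$ be the set of nodes of $C_0$. Choose an affine open neighbourhood $S$ of our point on which the boundary is given by $\prod_{e\in E}s_e=0$, with $(s_e):S\to\mathbb A^E$ smooth. Let $S^\circ$ be the complement of the boundary, and let $C_S$ be the universal curve.

For $e\in E$, the part of $C_S$ over $\{s_e=0\}$ lying beyond the node $e$ is a Cartier divisor $D_e$. Let $\beta_e\in\Lambda$ be the total degree of $\mathcal P_0$ on the part of $C_0$ beyond $e$. The total degree of $\cO(-D_e)$ beyond a node $e'$ is $1$ if $e'=e$ and $0$ otherwise. Hence the $T'$-torsor
$$\mathcal P_\beta=\cO\Big(-\sum_e\beta_eD_e\Big)$$
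has the same degree as $\mathcal P_0$ on every contracted component. A torsor of degree zero on all contracted components is the pull-back of a unique torsor on $X$. So $\mathcal Q\mapsto\mathcal P_\beta\otimes\pi^*\mathcal Q$ makes $S\times\Bun_{T'}$ a smooth neighbourhood of $(C_0,\mathcal P_0)$.

In this neighbourhood $o$ factors through the closed substack $S\times BT'$, where $\mathcal Q$ is trivial. We restrict to it and pull back along the smooth cover $S\to S\times BT'$. Then $\fM$ becomes the affine $S$-scheme $\mathbb V$ of finite type which classifies tuples of sections of the $\alpha_i(\mathcal P_\beta)$. The morphism $o$ becomes the map $S^\circ\times T'\to\mathbb V$ sending $(s,t)$ to the constant sections $\alpha_i(t)$. We have to find the integral closure of the image $A$ of $\cO(\mathbb V)$ in the normal ring $\cO(S^\circ\times T')$. It is the intersection of the discrete valuation rings of the function field which contain $A$.

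Such a ring $R$, with valuation $v$, contains $A$ if and only if it contains $\cO(S)$ and the sections $\alpha_i(t)$ extend to $C_R$. The surface $C_R$ is normal, so this can be checked along the components of its special fibre. The dual tree of that fibre is obtained from the tree of $C_0$ by contracting the edges with $v(s_e)=0$. Moreover, $D_e$ has multiplicity $v(s_e)$ along the components beyond $e$. It follows that $R$ contains $A$ if and only if it contains $\cO(S)$ and the monomials
$$\alpha_i(t)\prod_{e\prec Z}s_e^{-\alpha_i(\beta_e)}.$$
Here $1\le i\le r$, $Z$ runs through the components of $C_0$, and $e\prec Z$ means that $Z$ lies beyond $e$.

Together with the $s_e$, these monomials generate a subgroup of finite index in the character group of $\mathbb G_m^E\times T'$. The saturation of the monoid they generate defines a normal affine toric variety $Y$ with this open torus. The scheme $S\times_{\mathbb A^E}Y$ is smooth over $Y$, hence normal, and its coordinate ring is the integral closure of $A$. It is of finite type, so it is finite over $\mathbb V$. The preimage of the torus is $S^\circ\times T'$, as required.
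\end{proof}

\subsection{Openness of semistability}

\begin{lemma}\label{Lem:Open}
The locus $\cK^{ss}$ is an open substack of $\cK$, of finite type over $\Fq$.
\end{lemma}

\begin{proof}
Consider a family over a scheme of finite type. An unstable fibre has a filtration with $\lambda\in\mathcal R$ and $\deg f>m(f)\ge-\kappa|\lambda|$. By (H4), the reductions satisfying this lower bound form a scheme of finite type, on which $\deg f$ and the $m_i(f)$ are constructible functions. So the unstable locus is constructible.

It is also closed under specialisation. Over a discrete valuation ring, a reduction on the generic fibre extends across the generic point of the special fibre of $X$. It thus induces a reduction on the special fibre. By \eqref{Eq:Deg} its degree is at least the original one, since the new subbundles are the saturations of the flat limits of the old ones. Near that generic point $\pi$ is an isomorphism, so $\vp$ is defined there, and the $m_i(f)$ cannot increase.

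Finally, $\cK^{ss}$ is of finite type by Corollary \ref{Cor:Generic} and (H2).
\end{proof}

\subsection{Reduction to two propositions}

Let $R=k[[\varpi]]$, $K=k((\varpi))$ and $\xi\in\Sht(K)$. A \emph{model} of $\xi$ is a point of $\cH(R)$ whose generic fibre is identified with the image of $\xi$ in $\cH(K)$. As $\overline G$ is proper, $\vp$ extends across the generic point of $X_k\subset X_R$ and induces a section of $\cI$ over $X_k$. After multiplication by a power of $\varpi$, the isomorphism $V_i(\vp):V_i(\ta\cE_0)\to V_i(\cE_n)$ extends to $X_R$ and is non-zero on $X_k$. So this section is a degenerate shtuka, which we call the \emph{special fibre} of the model.

\begin{proposition}\label{Prop:Red}
Let $p$ be regular dominant, and let $\xi\in\Sht(K)$ be semistable over an algebraic closure of $K$.
\begin{enumerate}
\item Any two models of $\xi$ with stable special fibres are isomorphic as models.
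\item After a finite extension of $K$, there is a model with semistable special fibre.
\end{enumerate}
\end{proposition}

For a degenerate shtuka with $\vp=g\,e_Jh^{-1}$, let $\mathcal N$ be the quotient of $\g(\ta\cE_0)$ by the subbundle with generic fibre $\mathrm{Ad}(h)\mathfrak p_J^-$.

\begin{proposition}\label{Prop:Est}
Let $p$ be sufficiently regular.
\begin{enumerate}
\item A shtuka over $k$ is semistable if and only if $\nu(\cE_0)\le p$.
\item Every semistable degenerate shtuka satisfies $H^1(X_k,\mathcal N)=0$.
\end{enumerate}
\end{proposition}

These are proved in Sections \ref{Sec:Red} and \ref{Sec:Est}. We take them for granted in the rest of this section.

\subsubsection{Proof of Theorem \ref{Thm:Main}(2)}

The description of the preimage follows from \eqref{Eq:Fibre} and Proposition \ref{Prop:Est}(1). It remains to show that $\cK^{ss}\to\Loc\times\fM$ is smooth.

Let $A'\to A$ be a surjection of Artin local rings with residue field $k$, whose kernel $I$ is killed by the maximal ideal. Take an $A$-point of $\cK^{ss}$, together with lifts to $A'$ of its images in $\Loc$ and $\fM$. The Frobenius of $A'$ factors through $A$. So $\ta\cE_0$ has a canonical lift $\mathcal F$ to $X_{A'}$, which is the Frobenius twist of every lift of $\cE_0$.

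We first lift $\cE_n$ together with $\theta$, viewed as an isomorphism from $\mathcal F^{\ab}$. Since $G\to G^{\ab}$ is smooth with kernel $G'$ and $X$ is a curve, such lifts exist. They can be modified by any class in $H^1(X_k,\g(\cE_n))\otimes I$. As $D$ is affine, the isomorphism over $D$ of Section \ref{Subsec:Sht} lifts as well. Thus every choice gives an $A'$-point of $\cH$ over the given point of $\Loc$.

Next we have to lift $u$ along the smooth morphism \eqref{Eq:Ab}. The curve and its map to $X\times\cA$ are prescribed by the point of $\fM$. The obstruction lies in $H^1(C,u^*\Theta)\otimes I$, where from now on all objects are restricted to $k$. Modifying the lift of $\cE_n$ by a class changes the obstruction, up to sign, by the image of this class under the action map
\begin{equation}\label{Eq:Obs}
H^1(X_k,\g(\cE_n))\longrightarrow H^1(C,u^*\Theta).
\end{equation}
It therefore suffices to prove that \eqref{Eq:Obs} is surjective.

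By (W3), the bundle $u^*\Theta$ is a quotient of $\pi^*(\g(\cE_n)\oplus\g(\ta\cE_0))$. Since $R^1\pi_*\cO_C=0$ and $R^1\pi_*$ is right exact, we get $R^1\pi_*u^*\Theta=0$. So the cokernel of \eqref{Eq:Obs} is $H^1(X_k,\mathcal Q)$, where $\mathcal Q$ is the cokernel of $\g(\cE_n)\to\pi_*u^*\Theta$ modulo torsion. Again by (W3), the map $\g(\ta\cE_0)\to\mathcal Q$ is generically surjective, with generic kernel $\mathrm{Ad}(h)\mathfrak p_J^-$. It induces an injection $\mathcal N\to\mathcal Q$ with torsion cokernel. Hence $H^1(X_k,\mathcal Q)$ is a quotient of $H^1(X_k,\mathcal N)$, which vanishes by Proposition \ref{Prop:Est}(2). \qed

\subsubsection{Proof of Theorem \ref{Thm:Main}(3)}

By Proposition \ref{Prop:Toric}, the morphism
\begin{equation}\label{Eq:Proper}
\cK\times_\fM\fT\longrightarrow\cH
\end{equation}
is proper with finite diagonal. Together with Lemma \ref{Lem:Open}, this shows that $\bSht^{\le p}$ is of finite type with affine diagonal. As $X^n$ is proper, it is enough to prove properness over $\Fq$. In the valuative criteria we may take $R=k[[\varpi]]$, allow finite extensions of $K$, and assume that the generic point maps to the dense open substack $\Sht^{\le p}$. This last reduction follows as usual from Chow's lemma; see \cite[Chapter 7]{LMB00} and \cite{Ols05}.

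Consider two $R$-points with an isomorphism between their generic fibres. They define two models of one shtuka, whose special fibres are stable by Corollary \ref{Cor:Generic}. By Proposition \ref{Prop:Red}(1), the isomorphism extends to their images in $\cH$. It then extends to the two points, since \eqref{Eq:Proper} is separated. So the diagonal is proper and affine, hence finite.

Now let $\xi\in\Sht^{\le p}(K)$. By Propositions \ref{Prop:Est}(1) and \ref{Prop:Red}(2), after a finite extension it has a model with semistable special fibre. After a further extension, this model lifts along \eqref{Eq:Proper} to a point which extends $\xi$. The main component of its closed fibre is the special fibre of the model, so the lift lies in $\bSht^{\le p}$. \qed

\subsubsection{Proof of the corollaries}

Log regular schemes have projective toroidal desingularisations which are functorial for strict smooth morphisms \cite[Section 3.4]{IT14}. We apply this to a quasi-compact open substack of $\fT$ containing the image of $\bSht^{\le p}$. We obtain a smooth stack $\fT'$, proper and representable over that substack, in which $o$ is the complement of a normal crossings divisor. If the $\mu_j$ are minuscule, then $\Loc$ is smooth over $X^n$. So $\bSht^{\le p}\times_\fT\fT'$ is smooth over $X^n\times\fT'$ and proper over $X^n$. This proves Corollary \ref{Cor:NC}.

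The intersection complex $\mathrm{IC}_{\Loc}$ is universally locally acyclic over $X^n$ \cite{MV07}. By Theorem \ref{Thm:Main}(2), the extension by zero of $\mathrm{IC}$ to $\bSht^{\le p}$ is, up to shift and twist, a smooth pull-back of $\mathrm{IC}_{\Loc}\boxtimes o_!\overline\Q_\ell$. The second factor lives on a stack over a field, so this complex is again universally locally acyclic over $X^n$. For a proper morphism with finite diagonal, the direct images with and without compact support agree with $\overline\Q_\ell$-coefficients \cite{Ols15}. By proper base change they preserve local acyclicity. Hence $R\rho_!\mathrm{IC}$ is locally acyclic for the identity of $X^n$, which proves Corollary \ref{Cor:Lisse}. \qed

\section{Proof of Proposition \ref{Prop:Red}}\label{Sec:Red}

\subsection{The height of a model}

Models exist after a finite extension of $K$. Indeed, we may assume that $\cE_0$ is generically trivial, and extend it across the generic point of $X_k$ by a trivialisation. It then extends to $X_R$, because $G$-bundles extend across closed points of a regular surface \cite[Th\'eor\`eme 6.13]{CS79}. The modifications extend by the projectivity of $\Hk$. Changing the trivialisation by $\chi(\varpi)$, for a central cocharacter $\chi$, changes the order of $\theta$ along $X_k$ by $(q-1)\chi^{\ab}$. After a ramified extension we can make this order zero, and then $\theta$ extends.

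Fix a generator $\epsilon$ of the line $\det R\Gamma(X_K,\g(\cE_0))$. A model $x$ defines a lattice in this line, and hence an order $v_x(\epsilon)$. Let $v_x(V_i(\vp))$ be the order of $V_i(\vp)$ along the special fibre. The \emph{height} of $x$ is
$$\hgt(x)=-v_x(\epsilon)-\sum_i\delta_i\,v_x(V_i(\vp)).$$
We normalise all valuations by $v(\varpi)=1$, so that the height is unchanged by finite extensions of $K$.

Let $x$ and $y$ be two models over $R$. The completed local ring of $X_R$ at the generic point of $X_k$ is $F[[\varpi]]$, and $\tau(\varpi)=\varpi^q$. By the Cartan decomposition, the two bundles $\cE_0$ have trivialisations $\sigma_x$ and $\sigma_y$ over this ring with
$$\sigma_y=\sigma_x\cdot\lambda(\varpi)^{-1},\qquad\lambda\in X_*(T).$$
Since $\theta$ extends to both models, $(q-1)\lambda^{\ab}=0$, so $\lambda\in\Lambda$. The reduction of $\sigma_x$ modulo $\varpi$ and the cocharacter $\lambda$ define a filtration $f$ of the special fibre of $x$.

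\begin{lemma}\label{Lem:Compare}
We have $\hgt(y)-\hgt(x)\ge m(f)-\deg f$.
\end{lemma}

\begin{proof}
Passing from $\sigma_x$ to $\sigma_y$ multiplies the block $V_i(\vp)^{ab}$ by $\varpi^{-(\lambda,qb-a)}$. The blocks which are non-zero on the special fibre of $x$ are those of minimal order. Therefore
\begin{equation}\label{Eq:Comp1}
v_x(V_i(\vp))-v_y(V_i(\vp))\ge m_i(f).
\end{equation}

Let $\cV_x$ and $\cV_y$ be the bundles $\g(\cE_0)$ of the two models, let $\overline\cV=\cV_x/\varpi\cV_x$, and put $\mathcal W_l=\cV_y\cap\varpi^{-l}\cV_x$. For large $M$ we have $\mathcal W_M=\cV_y$ and $\mathcal W_{-M}=\varpi^M\cV_x$. Writing $\chi$ for the Euler characteristic on $X_k$, we get
$$v_y(\epsilon)-v_x(\epsilon)=\sum_{l=1-M}^M\chi(\mathcal W_l/\mathcal W_{l-1})-M\chi(\overline\cV).$$
Multiplication by $\varpi^l$ embeds $\mathcal W_l/\mathcal W_{l-1}$ into $\overline\cV$, with saturation $\overline\cV{}^{\ge l}$. The weights of $\lambda$ on $\g$ add up to zero, so the ranks of these subsheaves add up to $M\dim\g$. Riemann--Roch and \eqref{Eq:Deg} now give
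\begin{equation}\label{Eq:Comp2}
v_y(\epsilon)-v_x(\epsilon)=\sum_l\deg(\mathcal W_l/\mathcal W_{l-1})\le\deg f.
\end{equation}
The lemma follows from \eqref{Eq:Comp1} and \eqref{Eq:Comp2}.
\end{proof}

This proves Proposition \ref{Prop:Red}(1). If both special fibres are stable and $\lambda\ne0$, then $\hgt(y)>\hgt(x)$, and by symmetry $\hgt(x)>\hgt(y)$. So $\lambda=0$. The identification of the generic fibres then extends across the generic point of $X_k$. It extends to all of $X_R$, because $X_R$ is normal and $G$ is affine.

\subsection{Lowering the height}

\begin{lemma}\label{Lem:Descent}
Let $x$ be a model and let $f=f_\lambda$, with $\lambda\in\Lambda$, be a filtration of its special fibre such that $\deg f>m(f)$. Then, over a finite extension, there is a model $y$ with $\hgt(y)<\hgt(x)$ whose bundle $\cE_0$ has special fibre $\gr_f\cE_{0,k}$.
\end{lemma}

\begin{proof}
Choose \'etale local trivialisations of $\cE_0$ on $X_R$ whose restrictions to $X_k$ lie in the $P_\lambda$-reduction. The transition functions $g$ then lie in $P_\lambda$ modulo $\varpi$. Put $R'=k[[s]]$ with $s^N=\varpi$, where $N>|(\alpha,\lambda)|$ for all roots $\alpha$.

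Near the special fibre, $g$ is the product of an element of the unipotent radical of $P_{-\lambda}$, congruent to $1$ modulo $s^N$, and of an element of $P_\lambda$. So $\lambda(s)g\lambda(s)^{-1}$ is regular, and modulo $s$ it is the Levi component of $g$. These conjugated transition functions define a bundle on $X_{R'}$ with the same generic fibre and with special fibre $\gr_f\cE_{0,k}$. The modifications extend as before, and $\theta$ extends since $\lambda\in\Lambda$. Call this model $y$.

We compare $x$ and $y$ as in Lemma \ref{Lem:Compare}, using the $s$-adic valuation and a trivialisation $\sigma_x$ over $F[[\varpi]]$ adapted to the reduction. \'Etale locally on $X_{R'}$ we have $\cV_y=\lambda(s)^{-1}\cV_x$. Thus the sheaves $\mathcal W_l/\mathcal W_{l-1}$ are saturated, and \eqref{Eq:Comp2} is an equality. The $s$-adic orders of the blocks of $V_i(\vp)$ with respect to $\sigma_x$ lie in $N\Z$. So \eqref{Eq:Comp1} is also an equality when $N$ is large. Hence $\hgt(y)-\hgt(x)=(m(f)-\deg f)/N<0$.
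\end{proof}

The next lemma keeps this construction inside a substack of finite type.

\begin{lemma}\label{Lem:Bounded}
For all large $c$, every unstable degenerate shtuka with $|\nu(\cE_0)|\le c$ has a filtration $f=f_\lambda$, with $\lambda\in\Lambda$, such that $\deg f>m(f)$ and $|\nu(\gr_f\cE_0)|\le c$.
\end{lemma}

\begin{proof}
If $|\nu|>\kappa$, take the canonical reduction and let $\lambda$ be a positive multiple of $\nu$. Then $\deg f=|\lambda||\nu|>m(f)$, and $\gr_f\cE_0$ has type $\nu$.

If $|\nu|\le\kappa$, take a destabilising filtration with $\lambda\in\mathcal R$. It satisfies $\deg f\ge-\kappa|\lambda|$. By (H2) and (H4), the bundles $\gr_f\cE_0$ obtained in this way form a bounded family which does not depend on $c$.
\end{proof}

\subsection{Existence of a minimum}

Fix $c$ as in Lemma \ref{Lem:Bounded}, so large that some model of $\xi$ lies in the open substack $\cH_c\subset\cH$ where $|\nu(\cE_0)|\le c$.

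\begin{lemma}\label{Lem:Min}
Among the models of $\xi$ which lie in $\cH_c$, over all finite extensions of $K$, there is one of minimal height.
\end{lemma}

By Lemmas \ref{Lem:Descent} and \ref{Lem:Bounded}, the special fibre of such a model is semistable. So this lemma completes the proof of Proposition \ref{Prop:Red}.

\begin{proof}
Choose a smooth surjection $S\to\cH_c$ from an affine scheme of finite type. After refining $S$, we may fix a trivialisation of $\det R\Gamma(X_S,\g(\cE_0))$. By cohomology and base change, we may also assume that each $\mathrm{Hom}(V_i(\ta\cE_0),V_i(\cE_n))$ is, after any base change, the kernel of a fixed map of finite free modules.

On the $K$-scheme of finite type $Y=S\times_{\cH,\xi}\Spec K$, the element $\epsilon$ becomes a unit and $V_i(\vp)$ becomes a vector of regular functions. Choose $N>0$ with all $N\delta_i\in\Z$, and put
$$\Psi=\epsilon^N\bigotimes_iV_i(\vp)^{\otimes N\delta_i}:Y\longrightarrow\mathbb A^M.$$
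The valuation of a vector means the minimum of the valuations of its coordinates. A point $y\in Y(\overline K)$ whose image in $S$ is integral defines a model in $\cH_c$, of height $-v(\Psi(y))/N$. By Hensel's lemma, every model in $\cH_c$ arises in this way. We must therefore maximise $v(\Psi)$ on these points.

Let $Z$ be the closure of the image of $Y$ in $S_K\times\mathbb A^M$, and denote the second projection again by $\Psi$. We claim that $\Psi$ has no zero on $Z$. Otherwise, choosing a curve through a zero, we find a point of $Y(\overline K((t)))$ whose image in $Z$ extends to $\overline K[[t]]$ and satisfies $\Psi\equiv0$ modulo $t$. It defines a model over $\overline K[[t]]$ of the constant shtuka $\xi\otimes\overline K((t))$, of negative height for the $t$-adic valuation. The constant model has height zero, and its special fibre $\xi\otimes\overline K$ is semistable. This contradicts Lemma \ref{Lem:Compare}, applied with the residue field $\overline K$.

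Let $Z^0\subset Z(\overline K)$ be the set of points with integral image in $S$, and fix $z_0\in Z^0$. The points $z\in Z^0$ with $v(\Psi(z))\ge v(\Psi(z_0))$ are the points of an affinoid space. The coordinates $\Psi_j$ have no common zero on it, so it is covered by the finitely many rational subdomains $v(\Psi_j)=v(\Psi)$. On each of them $|1/\Psi_j|$ attains its maximum, by the maximum modulus principle \cite[6.2.1]{BGR84}. Thus $v(\Psi)$ attains its maximum on $Z^0$.

The set of points of $Z^0$ where it does so is open in $Z(\overline K)$ for the valuation topology. It therefore meets every Zariski dense open subset of $Z$, and in particular the image of $Y$.
\end{proof}

\section{Degree estimates for semistable objects}\label{Sec:Est}

It remains to prove Proposition \ref{Prop:Est}. All constants $c_1,c_2,\dots$ below depend only on $X$, $G$ and the $\mu_j$. Each lower bound imposed on $p$ is part of the meaning of ``sufficiently regular''.

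\subsection{Transversality}

Suppose that $\vp=\dot w\,z\,e_J$ in some frame, with $z\in M_J(F)$, and let $i\notin J$. Then $\vp_i$ has rank one. It factors through the quotient line bundle of weight $\omega_i$, of degree $-\deg f_{-\omega_i}$. Its image lies in the line subbundle of weight $w\omega_i$, of degree $\deg f_{w\omega_i}$. So \eqref{Eq:Phi} gives
\begin{equation}\label{Eq:RankOne}
\deg f_{w\omega_i}+\deg f_{-\omega_i}\ge-c_0.
\end{equation}

\begin{lemma}\label{Lem:Trans}
Assume that $\delta_i>c_0$ for all $i$. A semistable degenerate shtuka has a frame in which $\vp=z\,e_J$ with $z\in M_J(F)$.
\end{lemma}

\begin{proof}
Write $\vp=g\,e_Jh^{-1}$. Since $\tau$ is an automorphism of $F$, a change of frame achieves $h=1$. Now $g\in P_J^-(F)\dot wP_J(F)$ for some $w\in W$. By (W1), a further change of frame by an element of $P_J^-(F)$ gives $\vp=\dot w\,z\,e_J$. We have to show that $w\omega_i=\omega_i$ for all $i\notin J$.

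Suppose that $\lambda=w\omega_i-\omega_i\ne0$. By Lemma \ref{Lem:Concave} and \eqref{Eq:RankOne}, we have $\deg f_\lambda\ge-c_0$. If $\vp_j^{ab}\ne0$, then $b$ and $w^{-1}a$ are weights of $V_j^J$. Among the weights of $V_j$, these maximise the pairing with $\omega_i$. Hence $(\lambda,b)\le0\le(\lambda,a)$, and $m_j(f_\lambda)\le0$ for all $j$. For $j=i$ we have $b=\omega_i$ and $a=w\omega_i$, so
$$m_i(f_\lambda)=-\tfrac12(q+1)|\lambda|^2\le-1.$$
Thus $m(f_\lambda)\le-\delta_i<-c_0\le\deg f_\lambda$, which contradicts semistability.
\end{proof}

\subsection{Large slope gaps}

Suppose now that $\vp=z\,e_J$. This form is preserved by changes of frame in $M_J(F)$. Let $B_J=(B\cap M_J)U_J^-$ and $d=d_{B_J}$. We apply (H3) to the Levi quotient of the $P_J^-$-reduction, and choose the frame adapted to the canonical reduction of that $M_J$-bundle. For $j\in J$, the number $(\alpha_j,d)$ is then within a constant $c_1$ of the value of $\alpha_j$ on its Harder--Narasimhan type. In particular
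\begin{equation}\label{Eq:Siegel}
(\alpha_j,d)\ge-c_1\qquad\text{for }j\in J.
\end{equation}
We keep this frame until the end of the section.

\begin{lemma}\label{Lem:Gap}
There is a constant $c_2>0$ such that $m(f_{\omega_j})\le(\omega_j,p)$ for every $j\in J$ with $(\alpha_j,d)>c_2$.
\end{lemma}

\begin{proof}
As a $P_J^-$-module, $V_j^J$ is a quotient of $V_j$. It defines a quotient bundle $\cV$ of $V_j(\cE_0)$. The $B_J$-reduction filters $\cV$ by line bundles of degrees $(a,d)$, where $a$ runs through the weights of $V_j^J$. The first step is a subbundle $\mathcal L$ of degree $(\omega_j,d)$. Every other weight lies in $\omega_j-\alpha_j-\sum_{l\in J}\mathbb N\alpha_l$. By \eqref{Eq:Siegel}, it satisfies $(a,d)<(\omega_j,d)-c_0$ if $c_2$ is large enough.

The map $\vp_j$ induces a map $\ta\cV\otimes L_j\to\cV$, which is generically $z$ up to a scalar. For degree reasons it sends $\ta\mathcal L\otimes L_j$ into $\mathcal L$. So $z$ fixes the highest weight line of $V_j$, that is, $z\in P_{\omega_j}(F)$. Consequently, for every $l$, a non-zero block $\vp_l^{ab}$ satisfies $(\omega_j,a)\ge(\omega_j,b)$. This gives $m_l(f_{\omega_j})\le(q-1)(\omega_j,\omega_l)$. Multiplying by $\delta_l$ and summing over $l$ proves the lemma.
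\end{proof}

The following observation locates a large gap. Put $\zeta=\omega_1+\dots+\omega_r$.

\begin{lemma}\label{Lem:Max}
Let $x\in\Lambda_\Q$, and let $l$ be an index for which $t=(\omega_l,x)/(\omega_l,\zeta)$ is maximal. If $t>0$, then $(\alpha_l,x)>0$.
\end{lemma}

\begin{proof}
The vector $t\zeta-x$ is a non-negative combination of the simple roots other than $\alpha_l$. Hence $(\alpha_l,x)\ge t(\alpha_l,\zeta)>0$.
\end{proof}

From now on we assume that $\delta_i>c_0$ and $(\alpha_i,p)>c_1+c_2$ for all $i$.

\subsection{Proof of Proposition \ref{Prop:Est}(1)}

For a shtuka we have $J=\{1,\dots,r\}$. Suppose first that $\nu\le p$, and take any filtration with $\lambda$ dominant. The vector $\eta$ of Lemma \ref{Lem:Weight} is the dominant conjugate of $q\lambda-w''\lambda$ for some $w''\in W$. Using (H1), we obtain
$$m(f_\lambda)\ge(\delta,q\lambda-w''\lambda)\ge(q-1)(\delta,\lambda)=(\lambda,p)\ge(\lambda,\nu)\ge\deg f_\lambda.$$

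Suppose next that $\nu\not\le p$. Lemma \ref{Lem:Max}, applied to $x=\nu-p$, gives an index $l$ with $(\omega_l,\nu)>(\omega_l,p)$ and $(\alpha_l,\nu)>(\alpha_l,p)$. In our frame we then have $(\alpha_l,d)>c_2$ and $P_{\omega_l}\supseteq P_\nu$. By (H1) and Lemma \ref{Lem:Gap},
$$\deg f_{\omega_l}=(\omega_l,\nu)>(\omega_l,p)\ge m(f_{\omega_l}).$$
So the shtuka is not semistable. \qed

\subsection{Proof of Proposition \ref{Prop:Est}(2)}

By Lemma \ref{Lem:Trans} we may use the frame chosen above. Put $x=d-p$.

Let $i\notin J$. The pairing with $\omega_i$ is constant on the weights of each $V_j^J$, so $m(f_{\pm\omega_i})=\pm(\omega_i,p)$. We have $\deg f_{-\omega_i}=-(\omega_i,d)$, and hence $\deg f_{\omega_i}\ge(\omega_i,d)-c_0$ by \eqref{Eq:RankOne}. Semistability for these two filtrations gives
\begin{equation}\label{Eq:Out}
0\le(\omega_i,x)\le c_0\qquad\text{for }i\notin J.
\end{equation}

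Let $j\in J$. There is an integer $N>0$, depending only on $G$, such that $\lambda=\omega_j-N\sum_{i\notin J}\omega_i$ satisfies $P_\lambda\supseteq B_J$. By Lemma \ref{Lem:Concave},
$$\deg f_{\omega_j}\ge(\lambda,d)+N\sum_{i\notin J}\deg f_{\omega_i}\ge(\omega_j,d)-Nrc_0.$$
Together with semistability and Lemma \ref{Lem:Gap}, this yields
\begin{equation}\label{Eq:In}
(\omega_j,x)\le Nrc_0\qquad\text{for }j\in J\text{ with }(\alpha_j,d)>c_2.
\end{equation}

Now take $l$ and $t$ as in Lemma \ref{Lem:Max}. If $t>0$, then $(\alpha_l,d)>(\alpha_l,p)>c_2$, so one of \eqref{Eq:Out} and \eqref{Eq:In} applies to $l$. In all cases $t$ is bounded above by a constant. Thus every coefficient of $x$ in the basis of simple roots is at most a constant $c_3$. For $i\notin J$, the coefficient of $\alpha_i$ is non-negative by \eqref{Eq:Out}. Distinct simple roots have non-positive scalar product, so
$$(\alpha_i,d)\ge(\alpha_i,p)-c_4\qquad\text{for }i\notin J.$$

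Every root $\alpha\in\Phi^+\setminus\Phi_J$ involves some $\alpha_i$ with $i\notin J$. Using \eqref{Eq:Siegel}, we conclude that $(\alpha,d)>2g_X-2$ for all these roots, once all $(\alpha_i,p)$ exceed a constant. The $B_J$-reduction filters $\mathcal N=(\g/\mathfrak p_J^-)(\ta\cE_0)$ by line bundles of degrees $(\alpha,d)$, for $\alpha\in\Phi^+\setminus\Phi_J$. Hence $H^1(X_k,\mathcal N)=0$. \qed

\begin{thebibliography}{VLaf18}

\bibitem[AC14]{AC14} D. Abramovich and Q. Chen, \emph{Stable logarithmic maps to Deligne--Faltings pairs II}, Asian J. Math. 18 (2014).

\bibitem[AO01]{AO01} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001); arXiv:math/9808074.

\bibitem[Beh95]{Beh95} K. Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. 301 (1995).

\bibitem[BGR84]{BGR84} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

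\bibitem[BK05]{BK05} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[Bur92]{Bur92} J.-F. Burnol, \emph{Remarques sur la stabilit\'e en arithm\'etique}, Int. Math. Res. Not. (1992).

\bibitem[Cam19]{Cam19} J. Campbell, \emph{A resolution of singularities for Drinfeld compactifications by stable maps}, J. Algebraic Geom. 28 (2019).

\bibitem[CS79]{CS79} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).

\bibitem[Dri87]{Dri87} V. Drinfeld, \emph{Cohomology of compactified moduli varieties of $F$-sheaves of rank $2$}, Zap. Nauchn. Sem. LOMI 162 (1987).

\bibitem[FM94]{FM94} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).

\bibitem[GSW16]{GSW16} E. Gonz\'alez, P. Solis and C. Woodward, \emph{Stable gauged maps}, arXiv:1606.01384.

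\bibitem[GS13]{GS13} M. Gross and B. Siebert, \emph{Logarithmic Gromov--Witten invariants}, J. Amer. Math. Soc. 26 (2013).

\bibitem[HH23]{HH23} D. Halpern-Leistner and A. Fernandez Herrero, \emph{The structure of the moduli of gauged maps from a smooth curve}, arXiv:2305.09632.

\bibitem[Hei17]{Hei17} J. Heinloth, \emph{Hilbert--Mumford stability on algebraic stacks and applications to $\mathcal G$-bundles on curves}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[IT14]{IT14} L. Illusie and M. Temkin, \emph{Expos\'e VIII. Gabber's modification theorem (absolute case)}, Ast\'erisque 363--364 (2014).

\bibitem[Laf98]{Laf98} L. Lafforgue, \emph{Une compactification des champs classifiant les chtoucas de Drinfeld}, J. Amer. Math. Soc. 11 (1998).

\bibitem[Laf02]{Laf02} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[VLaf18]{VLaf18} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

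\bibitem[Lan75]{Lan75} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[LMB00]{LMB00} G. Laumon and L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[MV07]{MV07} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[ND07]{ND07} T. Ngo Dac, \emph{Compactification des champs de chtoucas et th\'eorie g\'eom\'etrique des invariants}, Ast\'erisque 313 (2007).

\bibitem[NV26]{NV26} T. Ngo Dac and Y. Varshavsky, \emph{On compactifications of stacks of shtukas}, arXiv:2612.09544.

\bibitem[Ols05]{Ols05} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).

\bibitem[Ols15]{Ols15} M. Olsson, \emph{Fujiwara's theorem for equivariant correspondences}, J. Algebraic Geom. 24 (2015).

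\bibitem[Rit01]{Rit01} A. Rittatore, \emph{Very flat reductive monoids}, Publ. Mat. Urug. 9 (2001).

\bibitem[Sch15]{Sch15} S. Schieder, \emph{The Harder--Narasimhan stratification of the moduli stack of $G$-bundles via Drinfeld's compactifications}, Selecta Math. 21 (2015).

\bibitem[Var04]{Var04} Y. Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. 10 (2004).

\bibitem[Xue20]{Xue20} C. Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[Yun24]{Yun24} Z. Yun, \emph{Introduction to Shtukas and their moduli}, arXiv:2411.10248.

\end{thebibliography}

\end{document}
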